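\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E_t}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Solve}{\textsc{Solve}}

\title{Optimal transport at zero temperature:\\ the assignment problem with real costs in $\tO(n^{5/2})$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Sinkhorn algorithm slows down as the temperature $\tau$ is lowered, and the fastest optimal transport solvers slow down as the precision of the costs grows. For the $n\times n$ assignment problem, the classical bound free of any such dependence is the $O(n^3)$ of the Hungarian method. We give a Las Vegas algorithm that solves this problem exactly, for arbitrary real costs, in $\tO(n^{5/2})$ expected operations. Costs are only added, subtracted, halved and compared. For arbitrary marginals, the same method takes $\tO(n^2\delta^{-3})$ operations to find a primal-dual pair that satisfies complementary slackness exactly and has marginal error at most $\delta$. Used to initialize Sinkhorn, it solves entropic optimal transport to marginal error $\delta$ within the same bound, whatever the temperature and the costs.
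\end{abstract}

\section{Introduction}

Given probability vectors $\mu\in\RR^m$ and $\nu\in\RR^n$ with positive entries and costs $C\in\RR^{m\times n}$, the optimal transport (OT) problem and its dual are
\begin{equation}\label{eq:OT}
\min_{\pi\ge0}\big\{\langle C,\pi\rangle:\ \pi\mathbf 1=\mu,\ \pi^\top\mathbf 1=\nu\big\}
=\max_{f,g}\big\{\mu^\top f+\nu^\top g:\ f_i+g_j\le C_{ij}\ \ \forall i,j\big\}.
\end{equation}
When $m=n$ and the marginals are uniform, as for two samples of equal size, this is the \emph{assignment problem}. Entropic OT at temperature $\tau>0$ asks instead for $f,g$ such that the matrix $\big(e^{(f_i+g_j-C_{ij})/\tau}\mu_i\nu_j\big)_{ij}$ has small \emph{marginal error}
\[
\mathrm{err}(\pi)=\|\pi\mathbf 1-\mu\|_1+\|\pi^\top\mathbf 1-\nu\|_1 .
\]

The Sinkhorn algorithm reaches error $\delta$ in about $\|C\|_\infty/(\tau\delta)$ iterations \cite{DGK18}. Wang \cite{Wan26} recently identified its limit as $\tau\to0$, the \emph{cold Sinkhorn} dynamics. This is a simplex-like method for \eqref{eq:OT}. Its potentials stay feasible, its plans live on the tight constraints, and its marginals improve until they are exact. His analysis shows that Sinkhorn needs order $1/\tau$ iterations to trace this curve. Following the curve directly takes a number of phases that can be bounded without reference to $C$ or $\tau$, but the bound he obtains is $2^{mn}$.

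This leads to a basic question: how fast can OT be solved if the running time may not depend on the costs or on the temperature at all? For assignment, the answer has been $O(n^3)$ since the early 1970s \cite{Kuh55,Tom71,EK72}. This cubic bound is a standard motivation for entropic regularization.

\textbf{We prove the following results.} Throughout, $\tO(\cdot)$ hides only polylogarithmic factors in the dimensions and in $1/\delta$.
\begin{itemize}
\item The assignment problem with arbitrary real costs can be solved exactly in $\tO(n^{5/2})$ expected operations. If only $N\ge n$ pairs are allowed, the bound is $\tO(n^{3/2}N^{1/2})$ (Theorem~\ref{thm:main}). To our knowledge, this is the first strongly polynomial bound of the form $O(n^{3-c})$ with $c>0$.
\item For arbitrary marginals, $\tO((m+n)^2\delta^{-3})$ operations give feasible potentials and a plan on their tight constraints with marginal error at most $\delta$ (Theorem~\ref{thm:general}). This is the kind of pair that cold Sinkhorn produces.
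\item Entropic OT can be solved to marginal error $\delta$ in $\tO((m+n)^2\delta^{-3})$ operations, uniformly over all $\tau>0$ and all $C$ (Corollary~\ref{cor:EOT}).
\end{itemize}
We do not obtain a subcubic \emph{exact} algorithm for general marginals.

\subsection{Related work}

\paragraph{Algorithms for assignment.}
For real costs on $N$ edges, the best bound we know of is $O(nN+n^2\log n)$ \cite{FT87}. Theorem~\ref{thm:main} improves it polynomially whenever $N\ge n^{1+c}$. For integer costs bounded by $U$, scaling gives $O(\sqrt n\,N\log(nU))$ \cite{GT89}, and interior point methods give almost linear time up to factors polynomial in $\log U$ \cite{BLN+20,CKL+22}. These bounds say nothing about real costs, or about integers with very many digits. We use \cite{BLN+20} as a subroutine, on integers with $O(\log n)$ bits only.

\paragraph{Shortest paths with real lengths.}
Single-source shortest paths with negative lengths reduce to assignment. For that special case, the Bellman--Ford bound was first beaten by Fineman \cite{Fin24}, and further improvements followed, starting with \cite{HJQ25}. We know of no reduction in the other direction, and we do not use these results.

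\paragraph{Matrix scaling.}
Strongly polynomial scaling algorithms are given in \cite{LSW00,DR24}. They depend logarithmically on $1/\delta$, but with a high power of $n$. For uniform marginals, \cite{LSW00} already preconditions Sinkhorn by solving an assignment problem. Corollary~\ref{cor:EOT} combines that idea with our faster preconditioner.

\paragraph{Origin of the tools.}
The reweighted sampling in Lemma~\ref{lem:committee} is Clarkson's \cite{Cla95}, in the form used for approximate matching by Assadi \cite{Ass24}. Solving a rounded instance to learn about the true one goes back to Tardos \cite{Tar85}. Lemma~\ref{lem:split} is the region growing argument of Leighton and Rao \cite{LR99}. Shifting potentials along an ordered decomposition is a step in the shortest path algorithm of \cite{BNW22}. The final balance with $\sqrt n$ augmenting paths is as in \cite{HK73,GT89}. The new ingredient is to use the \emph{disagreement} between sampled dual solutions twice: it locates the scale at which the instance falls apart, and it supplies the metric that cuts the instance at this scale.

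\medskip
Section~\ref{sec:prelim} fixes notation and collects the tools. Section~\ref{sec:alg} describes the algorithm and analyzes its steps. Section~\ref{sec:main} proves the main results, and Section~\ref{sec:ccl} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background on flows and potentials}

\paragraph{Model of computation.}
Real numbers can be added, subtracted, halved and compared at unit cost, and the usual operations on $O(\log n)$-bit words are available. Multiplying a real by a polynomially bounded integer then takes $O(\log n)$ operations. So does computing $\min(\lfloor x/y\rfloor,B)$ for $x\ge0$, $y>0$ and polynomially bounded $B$, by binary search. On integer inputs each operation lengthens the numbers by at most one bit, so an operation count in this model is a strongly polynomial bound.

\paragraph{Instances and flows.}
An \emph{instance} has rows $I$, columns $J$, vertex set $V=I\sqcup J$, costs $C\in\RR^{I\times J}$ and integer masses $a_v\ge1$ with $a(I)=a(J)=M$. In particular $|V|\le2M$. Put $b_v=a_v$ on rows and $b_v=-a_v$ on columns.

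A \emph{flow} is a nonnegative integer matrix $x$, with total $|x|$. Its \emph{excess} is
\[
z_i(x)=a_i-\sum_jx_{ij},\qquad z_j(x)=\sum_ix_{ij}-a_j .
\]
The excesses sum to zero. Orient each edge from its row to its column. For $H\subset V$, let $x^{\rm out}(H)$ and $x^{\rm in}(H)$ be the flow leaving and entering $H$. Then
\begin{equation}\label{eq:cut}
b(H)=z(x)(H)+x^{\rm out}(H)-x^{\rm in}(H).
\end{equation}
A flow is a \emph{partial plan} if its marginals are at most $a$, and its \emph{deficiency} is then $M-|x|$. A \emph{plan} has deficiency zero. Some plan can always be found greedily in time $O(M)$.

\paragraph{Potentials.}
The \emph{slack} of an edge under $p\in\RR^V$ is $s_{ij}(p)=C_{ij}-p_i+p_j$. In the notation of \eqref{eq:OT}, $f=p|_I$ and $g=-p|_J$. An edge is \emph{tight} if its slack is zero and \emph{violated} if it is negative. We call $p$ \emph{feasible} if it violates no edge.

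A \emph{state} is a pair $(p,x)$, where $p$ is feasible and $x$ is a partial plan on tight edges. A \emph{state on $S\subset I\times J$} is the same notion for the instance restricted to $S$. If it has deficiency zero, then $x$ is optimal among plans on $S$.

\subsection{Four known facts}

\begin{fact}[Hungarian step \cite{EK72,FT87}]\label{f:hung}
Suppose that $S$ supports a plan. Given a state on $S$ with positive deficiency, one run of Dijkstra's algorithm gives a state on $S$ with deficiency smaller by one, in time $O(|S|+M\log M)$.
\end{fact}

\begin{fact}[Normalization]\label{f:norm}
If $C\ge0$ and $(p,x)$ is a state on $S$, one run of Dijkstra's algorithm replaces $p$ by potentials in $[-\langle C,x\rangle,0]^V$ that still form a state on $S$ with $x$.
\end{fact}

Indeed, take an arc $i\to j$ of length $C_{ij}$ for each $(i,j)\in S$, and an arc $j\to i$ of length $-C_{ij}$ when $x_{ij}>0$. The new potential of $v$ is the least length of a possibly empty path starting at $v$. The old potentials make all reduced lengths nonnegative.

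\begin{fact}[Small integer costs \cite{BLN+20}]\label{f:int}
Suppose the costs are integers in $[0,M^{O(1)}]$; zero masses are allowed. Then an optimal plan $x$, and integer potentials in $[-\langle C,x\rangle,0]^V$ forming a state with it, can be computed in expected time $\tO((M+|V|)^2)$.
\end{fact}

The cited paper solves minimum-cost bipartite matching and shortest paths with negative lengths, for polynomially bounded integer data, in time $\tO(N+n^{3/2})$ with high probability. The potentials are the path lengths described above. They certify the answer, so a failed run can be repeated. With costs in $\{0,1\}$, Fact~\ref{f:int} also finds a largest partial plan on a given set of edges.

\begin{fact}[$\eps$-nets \cite{HW87}]\label{f:net}
Fix a probability distribution on a set system of VC dimension $k$, and $\eps\le1/2$. With probability at least $1/2$, a sample of $O(k\eps^{-1}\log\eps^{-1})$ independent points meets every set of the system whose probability exceeds $\eps$.
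\end{fact}

\subsection{Committees of potentials}

\begin{lemma}\label{lem:committee}
Let $C\ge0$, let $x^0$ be a plan with $\langle C,x^0\rangle\le R$, and let $1/M\le\eps\le1/10$. Put $T=\lceil2\eps^{-1}\log_2(2M^2)\rceil$. Given a state of deficiency $d_0$, one can compute potentials $p^1,\dots,p^T\in[-R,0]^V$ and plans $x^1,\dots,x^T$ such that
\begin{enumerate}
\item[(i)] $x^t$ is supported on edges that are tight for $p^t$;
\item[(ii)] each edge is violated by at most $\eps T$ of the $p^t$.
\end{enumerate}
The expected time is $\tO\big(T(M^2+d_0M/\eps)\big)$.
\end{lemma}

\begin{proof}
Give each edge weight $1$. In round $t$, sample $O(M\eps^{-1}\log\eps^{-1})$ edges in proportion to their weights. Let $S$ consist of the sample, the support of $x^0$ and the support of the given state. Starting from that state, $d_0$ Hungarian steps on $S$ give an optimal plan $x^t$ on $S$, of cost at most $R$. By Fact~\ref{f:norm} we may take its potentials $p^t$ in $[-R,0]^V$.

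The sets of edges violated by some $p$ are traces of halfspaces, so they have VC dimension $O(M)$. Since $p^t$ violates no sampled edge, Fact~\ref{f:net} shows that with probability at least $1/2$ it violates at most a fraction $\eps/4$ of the total weight. Check this in time $O(M^2)$, and repeat the round if it fails. Then double the weights of the violated edges.

The final total weight is at most $M^2(1+\eps/4)^T=M^{O(1)}$. So an edge is violated at most $\log_2M^2+\eps T/(4\ln2)\le\eps T$ times.
\end{proof}

We call $(p^t)_t$ a \emph{committee}. We write $\EE$ and $\Pr_t$ for the average and the frequency over $t\in\{1,\dots,T\}$.

\section{The algorithm}\label{sec:alg}

\subsection{Informal derivation}

\paragraph{The obstacle.}
One call to the integer solver reveals $O(\log n)$ digits of the optimal potentials. With real costs, polynomially many scales may matter, and each may settle only a few edges. We cannot afford to visit them in turn.

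\paragraph{Finding the right scale.}
The members of a committee are exact optima of sparse subproblems, so they take all scales into account. Let $\Delta$ be the finest precision to which they agree on nearly all vertices. These vertices form the \emph{core}, and quantiles of the committee give feasible potentials on it. The few remaining vertices are handled by a small recursive call. The result is a feasible potential whose edges of slack at most $2\Delta$ carry almost all of the mass. All coarser scales have been skipped.

\paragraph{Cutting at that scale.}
The integer solver then refines this potential to precision $\Delta/\mathrm{poly}(M)$, where the committee no longer agrees. Its disagreement is a metric in which nearly tight edges are short on average, but no large set has small diameter. So the instance splits into smaller pieces, at the price of a little mass.

\paragraph{Paying for the committee.}
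To end with deficiency $d$, we need $\eps\approx d/M$. A warm start with a slightly larger deficiency makes each member cost about $M^2$, for a total of $M^3/d$. Finishing with $d$ Hungarian steps costs $dM^2$, and $d=\sqrt M$ gives $M^{5/2}$.

\subsection{Formal definition}

Let $M_0$ be the mass of the original instance. The parameters
\[
L=\lceil\log_2(8M_0)\rceil,\qquad \gamma=2^{-26}/L
\]
stay fixed throughout the recursion.

The procedure $\Solve$ takes an instance of mass $M\le M_0$ with $C\ge0$, a \emph{reference plan} $x^0$ and a \emph{tolerance} $d>0$. Let $\theta$ be the largest cost on the support of $x^0$, and let $R=M\theta$. The procedure must return a state $(p,x)$ with
\begin{equation}\label{eq:spec}
M-|x|\le d\qquad\text{and}\qquad\langle C,x\rangle\le8M^3\theta .
\end{equation}
The second condition is what allows solutions of different pieces to be combined.

\begin{definition}[The procedure $\Solve$]\label{def:solve}\leavevmode
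\begin{enumerate}
\item[0.] \emph{Base cases.} If $d\ge M$, return $(0,0)$. Otherwise let $\eps$ be the largest power of two with $\eps M\le2^{-14}\gamma d/L$. If $\eps M<1$, apply $M$ Hungarian steps to $(0,0)$ and return the result. From now on, $1\le\eps M<\gamma M$.

\item[1.] \emph{Committee.} Call $\Solve$ on the same instance with tolerance $8d/\gamma$. Use the resulting state in Lemma~\ref{lem:committee} to obtain $(p^t,x^t)_{t\le T}$.

\item[2.] \emph{Core.} For $r,v\in V$, discard the $\lfloor T/10\rfloor$ smallest and the $\lfloor T/10\rfloor$ largest of the numbers $p^t_v-p^t_r$. Let $Q_r(v)$ be the interval spanned by the others. Let $\Delta\ge0$ be the least number for which some $r$ has
\[
a(K)\ge(2-4\gamma)M,\qquad\text{where } K=\{v:\ Q_r(v)\text{ has length at most }\Delta\}.
\]
Fix such $r$ and $K$. Set $\bar p_i=\min Q_r(i)$ for rows $i\in K$, and $\bar p_j=\max Q_r(j)$ for columns $j\in K$.

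\item[3.] \emph{Periphery.} Let $Y=V\setminus K$. Add to $Y$ a row $i_0$ of mass $a(Y\cap J)+\lceil\gamma M\rceil$ and a column $j_0$ of mass $a(Y\cap I)+\lceil\gamma M\rceil$. The new costs are $C_{i_0j_0}=0$ and
\[
C_{ij_0}=\min\Big(R,\min_{j\in K\cap J}(C_{ij}+\bar p_j)\Big),\qquad
C_{i_0j}=\min\Big(R,\min_{i\in K\cap I}(C_{ij}-\bar p_i)\Big).
\]
Call $\Solve$ on this instance with tolerance $\eps M$ and any reference plan. (Its costs are at least $-R$. Add $R$ to them for the call, then subtract $R$ from the row potentials.) Shift the potentials so that $i_0$ has potential $0$, and use them as $\bar p$ on $Y$.

\item[4.] \emph{Refinement.} Find a largest partial plan $\bar x$ on the edges with $s_{ij}(\bar p)\le2\Delta$. If $\Delta=0$, return $(\bar p,\bar x)$. Otherwise compute $(p',x')$ by Lemma~\ref{lem:refine}.

\item[5.] \emph{Splitting.} Divide most of $x'$ into ordered pieces of masses $M_1,M_2,\dots$ by Lemma~\ref{lem:split}.

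\item[6.] \emph{Gluing.} Call $\Solve$ on piece $k$, with costs $s(p')$, its part of $x'$ as reference plan, and tolerance $d_k=(1-\gamma/2)\,dM_k/M$. Combine the results by Lemma~\ref{lem:glue}.
\end{enumerate}
\end{definition}

\subsection{Properties of the steps}

In this section we consider a call that passes Step 0, and we assume that its recursive calls satisfy \eqref{eq:spec}. Since $p^t\in[-R,0]^V$, we have $\Delta\le2R$, and $|\bar p_v|\le R$ on $K$. The periphery instance has mass $a(Y)+\lceil\gamma M\rceil\le6\gamma M$.

Call a vertex of $Y$ \emph{extreme} if it is a row with $\bar p_i=R$ or a column with $\bar p_j=-R$.

\begin{lemma}\label{lem:ext}
The potential $\bar p$ is feasible, with $\bar p_i\le R$ on rows and $\bar p_j\ge-R$ on columns. There is a flow $y^0$ on its tight edges, with $|y^0|\le M$, such that
\begin{itemize}
\item rows of $Y$ have nonnegative excess and columns of $Y$ have nonpositive excess;
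\item the sum of $|z_v(y^0)|$ over the non-extreme $v\in Y$ is at most $2\eps M$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a row $i$ and a column $j$ in $K$. Each of the conditions $p^t_i-p^t_r\ge\bar p_i$ and $p^t_j-p^t_r\le\bar p_j$ fails for at most $T/10$ indices. The condition $s_{ij}(p^t)\ge0$ fails for at most $\eps T$ indices. So all three hold for some $t$, and $s_{ij}(\bar p)\ge s_{ij}(p^t)\ge0$.

In the periphery solution, row $i_0$ ships more than $a(Y\cap J)$ units, because $\eps M<\gamma M$. So $(i_0,j_0)$ carries flow and is tight, and $j_0$ also has potential $0$. Therefore $\bar p_i\le C_{ij_0}$ and $\bar p_j\ge-C_{i_0j}$ on $Y$. This gives the stated bounds, and feasibility of the edges between $Y$ and $K$. Edges within $Y$ are feasible by construction.

To build $y^0$, keep the periphery flow within $Y$. If a non-extreme row $i$ sends flow to $j_0$, then $\bar p_i=C_{ij_0}<R$. So the minimum defining $C_{ij_0}$ is attained at a column $j\in K$, the edge $(i,j)$ is tight, and we move the flow there. Treat non-extreme columns in the same way, and discard all other flow. Non-extreme vertices keep their marginals from the periphery solution, whose deficiency is at most $\eps M$.
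\end{proof}

The flow $y^0$ may be far from balanced on the core. The committee shows that almost all of this imbalance can be removed along nearly tight edges.

\begin{lemma}\label{lem:hall}
The partial plan $\bar x$ of Step 4 has deficiency at most $7\eps M$.
\end{lemma}

\begin{proof}
Choose $\lambda>2\Delta$ smaller than every slack of $\bar p$ that exceeds $2\Delta$. We run the primal-dual method from $y=y^0$ and $q=0$, keeping $\bar p+q$ feasible and $y$ on its tight edges. This is needed only for the proof.

Let $Z$ be the set of vertices reachable from vertices of positive excess, moving forward along tight edges and backward along edges with flow. If $Z$ contains a vertex of negative excess, augment $y$ by one unit along such a path. Otherwise raise $q$ on $Z$ at unit speed, until a new edge becomes tight. Stop when the total time spent raising is $\lambda$. This takes finitely many events, since $Z$ only grows between augmentations.

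Write $z=z(y)$ for the final excess. Each $z_v$ lies between $0$ and $z_v(y^0)$, and
\[
0\le q\le\lambda,\qquad q_v=\lambda\ \text{ if }z_v>0,\qquad q_v=0\ \text{ if }z_v<0 .
\]
Each row sum of $y$ lies between $a_i$ and the row sum of $y^0$, so $|y|\le2M$. An edge used by $y$ has $s_{ij}(\bar p)=q_i-q_j\le\lambda$, hence $s_{ij}(\bar p)\le2\Delta$.

Define
\[
h^t_v=p^t_v-p^t_r-\bar p_v-q_v,\qquad H_t=\{v:\ h^t_v<-\lambda/2\},
\]
so that $s_{ij}(p^t)=s_{ij}(\bar p+q)-h^t_i+h^t_j$. Edges used by $x^t$ have $h^t_i\ge h^t_j$, so none of them leaves $H_t$. By \eqref{eq:cut}, $b(H_t)\le0$. Applying \eqref{eq:cut} to $y$ now gives $z(H_t)\le y^{\rm in}(H_t)$. An edge of $y$ that enters $H_t$ has $h^t_i>h^t_j$, so it is violated by $p^t$. Hence
\begin{equation}\label{eq:upper}
\EE\,z(H_t)\le\eps|y|\le2\eps M .
\end{equation}

Say that $t$ \emph{misplaces} $v$ if $z_v>0$ and $v\notin H_t$, or if $z_v<0$ and $v\in H_t$.
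\begin{itemize}
\item If $v\in K$ and $p^t_v-p^t_r\in Q_r(v)$, then $|p^t_v-p^t_r-\bar p_v|\le\Delta<\lambda/2$, and $v$ is not misplaced. So a core vertex is misplaced with frequency at most $1/5$.
\item An extreme vertex is never misplaced, by the sign of its excess and the bound $|p^t_v-p^t_r|\le R$.
\item The other vertices have total $|z_v|$ at most $2\eps M$.
\end{itemize}
Put $\beta=\sum_v(z_v)_+=\|z\|_1/2$. Then $z(H_t)$ equals $\beta$ minus the total $|z_v|$ of the misplaced vertices, so
\[
\EE\,z(H_t)\ge\beta-\tfrac25\beta-2\eps M .
\]
Together with \eqref{eq:upper}, this gives $\beta\le7\eps M$.

Finally, remove flow from $y$ until no marginal exceeds $a$. We have $|y|=M-\sum_i(z_i)_++\sum_i(z_i)_-$, and we remove at most $\sum_i(z_i)_-+\sum_j(z_j)_+$. The remaining partial plan has deficiency at most $\beta$.
\end{proof}

If $\Delta=0$, then $(\bar p,\bar x)$ is a state, and its edges cost $\bar p_i-\bar p_j\le2R$. So \eqref{eq:spec} holds. From now on assume $\Delta>0$. Let $P$ be the least power of two with $P\ge128M^5$, and put
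\begin{equation}\label{eq:scales}
\theta'=\frac{\Delta}{P},\qquad \kappa=8M^3\theta',\qquad \Theta=2M\kappa,\qquad\text{so that}\quad \Theta\le\frac{\Delta}{8M}\le\frac{\eps\Delta}{8}.
\end{equation}

\begin{lemma}\label{lem:refine}
In expected time $\tO(M^2)$ one can find a feasible $p'$ and a partial plan $x'$ with the marginals of $\bar x$, such that $s'=s(p')$ satisfies
\[
s'_{ij}\le\theta'\ \text{ whenever }x'_{ij}>0,\qquad s_{ij}(\bar p)\le s'_{ij}+2M\Delta\ \text{ for all }i,j .
\]
\end{lemma}

\begin{proof}
Apply Fact~\ref{f:int} to the marginals of $\bar x$ and the costs
\[
\hat C_{ij}=\min\big(\lfloor s_{ij}(\bar p)/\theta'\rfloor,\ 2PM+1\big).
\]
The plan $\bar x$ costs at most $2PM$. So the optimal plan $x'$ uses no truncated cost, and its potentials $\hat p$ lie in $[-2PM,0]^V$. Put $p'=\bar p+\theta'\hat p$. Then
\[
s'_{ij}=s_{ij}(\bar p)-\theta'(\hat p_i-\hat p_j)\ge s_{ij}(\bar p)-\theta'\hat C_{ij}\ge0 .
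\]
On the support of $x'$ the first inequality is an equality, so $s'_{ij}<\theta'$ there. The last claim follows from $\theta'\cdot2PM=2M\Delta$.
\end{proof}

View $x'$ as a set $U$ of at most $M$ \emph{units}, each with a row $i(u)$ and a column $j(u)$. Draw an arc $u\to u'$ when $s'_{i(u)j(u')}\le\Theta$.

We turn the committee into a directed metric. Let $h^t=p^t-p'$, and let $m_t$ be a median of $(h^t_{i(u)})_{u\in U}$. Let $\varphi^t_v$ be $8(h^t_v-m_t)/\Delta$, clipped to $[-1,1]$. Define
\[
D(v,v')=\EE(\varphi^t_v-\varphi^t_{v'})_+,\qquad
\ell(u)=3\eps+D(i(u),j(u))+D(j(u),i(u)).
\]
The function $D$ satisfies the triangle inequality.

\begin{lemma}\label{lem:metric}
The following hold.
\begin{enumerate}
\item[(a)] If $s'_{ij}\le\Theta$, then $D(i,j)\le3\eps$.
\item[(b)] $\sum_{u\in U}\ell(u)\le23\eps M$.
\item[(c)] For each $w\in V$, at least one of the functions $\psi=D(w,\cdot)$ and $\psi=D(\cdot,w)$ has this property: at most $(1-\gamma)M$ units have $\psi\le1/256$ at both endpoints.
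\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $s_{ij}(p^t)=s'_{ij}-h^t_i+h^t_j$. If $p^t$ does not violate $(i,j)$, then $h^t_i-h^t_j\le\Theta$, and so $\varphi^t_i-\varphi^t_j\le\eps$ by \eqref{eq:scales}. The other indices have frequency at most $\eps$, and the difference never exceeds $2$.

(b) Fix $t$ and $\xi\in(-1,1)$, and let $H=\{v:\varphi^t_v>\xi\}$. Edges used by $x^t$ have $h^t_i-h^t_j=s'_{ij}\ge0$, so none of them enters $H$. Hence $b(H)\ge0$. By \eqref{eq:cut} and Lemma~\ref{lem:hall},
\[
(x')^{\rm in}(H)\le(x')^{\rm out}(H)+7\eps M .
\]
Integrating over $\xi$ and averaging over $t$ gives
\[
\sum_uD(j(u),i(u))\le\sum_uD(i(u),j(u))+14\eps M .
\]
By (a), the sum on the right is at most $3\eps M$. So $\sum_u\ell(u)\le(3+3+17)\eps M$.

(c) Let $\rho=1/256$, and suppose that both functions fail. Then there is a set $X$ of more than $(1-2\gamma)M$ units, all of whose endpoints $v$ satisfy $\EE|\varphi^t_v-\varphi^t_w|\le2\rho$.

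For each $t$, the median property gives at least $|X|-|U|/2\ge|X|/4$ units $u\in X$ with $\varphi^t_{i(u)}\varphi^t_w\le0$. For those units, $|\varphi^t_{i(u)}-\varphi^t_w|\ge|\varphi^t_w|$. Averaging over $X$ and $t$ yields $\EE|\varphi^t_w|\le8\rho$. Hence $\EE|\varphi^t_v|\le10\rho$ for each endpoint $v$ of $X$, and
\[
\Pr\nolimits_t\big(|\varphi^t_v|=1\text{ or }|\varphi^t_w|=1\big)\le18\rho<1/10 .
\]
For all other $t$ we have $|h^t_v-h^t_w|\le\Delta/4$. That is, $p^t_v-p^t_w$ is within $\Delta/4$ of $p'_v-p'_w$. So $Q_w(v)$ has length at most $\Delta/2$.

The endpoints of $X$ have total mass at least $2|X|>(2-4\gamma)M$. This contradicts the minimality of $\Delta$ in Step 2.
\end{proof}

\begin{lemma}\label{lem:split}
In time $\tO(M^2T)$ one can find disjoint nonempty sets $U_1,U_2,\ldots\subset U$, of sizes $M_k$, such that
\[
M_k\le(1-\gamma)M,\qquad \sum_kM_k\ge M-\gamma d/2,
\]
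and no arc goes from $U_k$ to $U_l$ with $l<k$.
\end{lemma}

\begin{proof}
Start with $X=U$. While $X$ is nonempty, pick $u_0\in X$ and take $\psi$ from Lemma~\ref{lem:metric}(c) with $w=i(u_0)$. For $u\in X$, put
\[
\alpha_u=\min\big(\psi(i(u)),\psi(j(u))\big)-3\eps,\qquad
\beta_u=\max\big(\psi(i(u)),\psi(j(u))\big).
\]
The triangle inequality gives $\beta_u-\alpha_u\le\ell(u)$. For $\rho\ge0$, define
\[
B_\rho=\{u\in X:\beta_u\le\rho\},\qquad \partial_\rho=\{u\in X:\alpha_u\le\rho<\beta_u\}.
\]
Let $F(\rho)$ be the sum over $u\in X$ of the length of $[\alpha_u,\beta_u)\cap(-\infty,\rho]$. Its right derivative is $|\partial_\rho|$. The unit $u_0$ gives $F(0)\ge3\eps$, and $F\le23\eps M$ by Lemma~\ref{lem:metric}(b). So $\ln F$ grows by at most $\ln(8M)\le L$ in total, and some $\rho\in[0,1/256)$ satisfies
\begin{equation}\label{eq:grow}
|\partial_\rho|\le256L\,F(\rho)\le256L\sum_{u\in B_\rho\cup\partial_\rho}\ell(u).
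\end{equation}
Choose $\rho\in[0,1/256)$ for which the outer inequality in \eqref{eq:grow} holds. Make $B_\rho$ a piece if it is nonempty, discard $\partial_\rho$, and remove both from $X$. This removes $u_0$, and $|B_\rho|\le(1-\gamma)M$ by the choice of $\psi$.

Units left in $X$ have $\psi>\rho+3\eps$ at both endpoints. If $\psi=D(w,\cdot)$, Lemma~\ref{lem:metric}(a) shows that no arc goes from $B_\rho$ to them, and we place $B_\rho$ after all pieces created later. If $\psi=D(\cdot,w)$, no arc goes from them to $B_\rho$, and we place it before.

Summing \eqref{eq:grow}, at most $256\cdot23\,L\eps M$ units are discarded. Adding the deficiency $7\eps M$ of $x'$, the loss is at most $2^{13}L\eps M\le\gamma d/2$.

There are at most $M$ rounds. In each, we compute both candidates for $\psi$ in time $O(MT)$ and sweep through the sorted $\alpha_u,\beta_u$. No division by a real number is needed, since we can work with $T\Delta\cdot D$.
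\end{proof}

Two units that share a row or a column are joined by arcs in both directions. So distinct pieces have no vertex in common. Piece $k$ thus defines an instance of mass $M_k$ on the endpoints of $U_k$, with the marginals of $U_k$ as masses and $s'\ge0$ as costs. Its reference plan $U_k$ uses only costs at most $\theta'$.

\begin{lemma}\label{lem:glue}
The states returned in Step 6 can be combined, in time $\tO(M^2)$, into a state satisfying \eqref{eq:spec}.
\end{lemma}

\begin{proof}
Let $(q^k,y^k)$ be the state returned for piece $k$. By \eqref{eq:spec}, $\langle s',y^k\rangle\le\kappa$. By Fact~\ref{f:norm}, we may assume that $q^k$ takes values in $[-\kappa,0]$. Put
\[
x=\sum_ky^k,\qquad p_v=p'_v+q^k_v+k\kappa\quad\text{for $v$ in piece $k$}.
\]
For a row $i$ in piece $k$ and a column $j$ in piece $l$,
\[
s_{ij}(p)=s'_{ij}-q^k_i+q^l_j+(l-k)\kappa .
\]
If $l=k$, this is nonnegative, and zero on the support of $y^k$. If $l>k$, it is at least $s'_{ij}-\kappa+\kappa\ge0$. If $l<k$, the absence of arcs gives $s'_{ij}>\Theta=2M\kappa$. As there are at most $M$ pieces, the slack is again nonnegative.

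Vertices outside the pieces carry no flow. Give each such column the potential $\max_i(p_i-C_{ij})$, over the rows $i$ in pieces. Then give each remaining row the potential $\min_j(C_{ij}+p_j)$. Now $(p,x)$ is a state, and its deficiency is at most $\gamma d/2+\sum_kd_k\le d$.

An edge used by $x$ has $s'_{ij}\le\kappa\le\Delta$. By Lemmas~\ref{lem:ext} and~\ref{lem:refine}, and since $\Delta\le2R$,
\[
C_{ij}=s_{ij}(\bar p)+\bar p_i-\bar p_j\le(2M+1)\Delta+2R\le8MR .
\]
So $\langle C,x\rangle\le8M^2R=8M^3\theta$.
\end{proof}

\section{Running times independent of the costs}\label{sec:main}

\subsection{Main result}

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that, for any $C\in\RR^{n\times n}$, computes an optimal assignment and optimal dual potentials in $\tO(n^{5/2})$ expected operations. If only $N\ge n$ pairs are allowed and they contain a perfect matching, the bound is $\tO(n^{3/2}N^{1/2})$.
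\end{theorem}

We first prove a trade-off between deficiency and time.

\begin{proposition}\label{prop:solve}
For any instance of mass $M$ with real costs and any $0<d<M$, a state of deficiency at most $d$ can be computed in $\tO(M^3/d)$ expected operations.
\end{proposition}

\begin{proof}
Add a constant to make the costs nonnegative, take any reference plan, and call $\Solve$. The recursion is finite: each recursive call either has smaller mass, or has the same mass and a tolerance multiplied by $8/\gamma$. Both base cases satisfy \eqref{eq:spec}. By induction and Lemmas~\ref{lem:ext}--\ref{lem:glue}, so does every call.

Consider a call with parameters $M$ and $d<M$. We claim that its own work has expectation at most $AM^3/d$, for some $A=L^{O(1)}$. Here we exclude its recursive calls, except for a warm start that returns immediately. By the choice of $\eps$,
\[
\eps M>2^{-15}\gamma d/L .
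\]
In the base case $\eps M<1$, this gives $d=O(L^2)$, and the Hungarian steps cost $O(M^3)$. Otherwise $T=L^{O(1)}M/d$, and the warm start has deficiency $d_0\le8d/\gamma=O(L^3\eps M)$. So Step 1 costs $L^{O(1)}TM^2$ by Lemma~\ref{lem:committee}. Steps 2 and 5 have the same bound, and the other steps cost $L^{O(1)}M^2$. This proves the claim.

Give a call with parameters $(M,d)$ the weight $M^3/d$. The weights of its recursive calls are bounded as follows:
\begin{align*}
\text{warm start:}\qquad &\frac{M^3}{8d/\gamma}=\frac\gamma8\cdot\frac{M^3}{d},\\
\text{periphery:}\qquad &\frac{(6\gamma M)^3}{\eps M}\le2^{23}L\gamma^2\cdot\frac{M^3}{d}=\frac\gamma8\cdot\frac{M^3}{d},\\
\text{pieces:}\qquad &\sum_k\frac{M_k^3}{d_k}=\frac{M\sum_kM_k^2}{(1-\gamma/2)\,d}\le\frac{1-\gamma}{1-\gamma/2}\cdot\frac{M^3}{d}\le\Big(1-\frac\gamma2\Big)\frac{M^3}{d}.
\end{align*}
Their sum is at most $(1-\gamma/4)M^3/d$, whatever the random choices. The periphery and the pieces have tolerance smaller than their mass, so the claim applies to them. By induction, the total expected time is at most $(4A/\gamma)M^3/d$.
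\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E$ be the set of allowed pairs, with $N=n^2$ in the complete case. Give every other pair the cost $1+2n\max_E|C_{ij}|$. Then a plan on $E$ is cheaper than any plan that leaves $E$.

Apply Proposition~\ref{prop:solve} with unit masses and $d=\frac12n^{3/2}N^{-1/2}$. Let $S$ be the union of $E$ and the support of the resulting partial plan. At most $d$ Hungarian steps on $S$ give a state on $S$ of deficiency zero. Its plan is optimal on $S$, so it lies in $E$, and its potentials certify optimality. The expected time is $\tO(n^3/d+dN)=\tO(n^{3/2}N^{1/2})$.
\end{proof}

\subsection{Arbitrary marginals and the Sinkhorn algorithm}

\begin{theorem}\label{thm:general}
For any $\mu,\nu,C$ as in \eqref{eq:OT} and $\delta\in(0,1)$, one can compute potentials $f,g$ and a probability matrix $\pi$ with
\[
f_i+g_j\le C_{ij}\ \text{ for all }i,j,\qquad f_i+g_j=C_{ij}\ \text{ if }\pi_{ij}>0,\qquad \mathrm{err}(\pi)\le\delta,
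\]
in $\tO((m+n)^2\delta^{-3})$ expected operations. If $m=n$ and the marginals are uniform, the bound is $\tO(n^2\delta^{-1})$.
\end{theorem}

\begin{proof}
Put $d=m+n$ and $W=\lceil8d/\delta\rceil$. Take the masses $\lceil W\mu_i\rceil$ and $\lceil W\nu_j\rceil$, and increase one mass on the lighter side to balance them. Then $W\le M\le W+d$. Proposition~\ref{prop:solve} gives a state $(p,x)$ of deficiency at most $d$, in time $\tO(d^2\delta^{-3})$.

The marginals of $x$ are within total $\ell_1$ distance $4d$ of $(W\mu,W\nu)$, and $|x|$ is within $d$ of $W$. So $\pi=x/|x|$ has error at most $6d/W\le\delta$. In the uniform case, use unit masses and $d=\delta n/4$.
\end{proof}

\begin{corollary}\label{cor:EOT}
Allow real multiplication, division, $\exp$ and $\log$ at unit cost. For any $\mu,\nu,C$, any $\tau>0$ and any $\delta\in(0,1)$, one can compute $f,g$ with
\[
\mathrm{err}\Big(\big(e^{(f_i+g_j-C_{ij})/\tau}\mu_i\nu_j\big)_{ij}\Big)\le\delta
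\]
in $\tO((m+n)^2\delta^{-3})$ expected operations. If $m=n$ and the marginals are uniform, the bound is $\tO(n^2\delta^{-2})$.
\end{corollary}

\begin{proof}
Let $(f,g,\pi)$ come from Theorem~\ref{thm:general} with error $\delta/2$, and let $\mu',\nu'$ be the marginals of $\pi$. Keep only the rows and columns where they are positive. The matrix $A_{ij}=e^{(f_i+g_j-C_{ij})/\tau}$ has entries at most $1$, equal to $1$ on the support of $\pi$. So $\pi^0=A/\sum_{ij}A_{ij}$ satisfies $\mathrm{KL}(\pi\,|\,\pi^0)\le\log(mn)$.

Run Sinkhorn from $\pi^0$ with targets $\mu',\nu'$, and argue as in \cite{AWR17}. A row rescaling lowers $\mathrm{KL}(\pi\,|\,\pi^k)$ by exactly $\mathrm{KL}(\mu'\,|\,\pi^k\mathbf 1)$, and likewise for columns. After the first step, only the marginal about to be rescaled is incorrect. By Pinsker's inequality, some iterate among the first $O(\delta^{-2}\log(mn))$ has error at most $\delta/4$ with respect to $\mu',\nu'$.

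Restore the omitted rows and columns, with scaling factors so small that the new entries sum to at most $\delta/8$. The resulting matrix has error at most $\delta$. It is a diagonal scaling of $(e^{-C_{ij}/\tau})_{ij}$, so it has the required form.
\end{proof}

\section{Conclusion}\label{sec:ccl}

The cubic cost of the Hungarian method is not intrinsic to assignment with real costs. Moreover, at a fixed marginal accuracy, the time needed for entropic OT on $n\times n$ matrices is nearly quadratic, uniformly down to zero temperature.

\textbf{On the technical side,} the constants and logarithmic factors are large, and we make no claim of practicality. The exponent $5/2$ comes from using about $M/d$ committee members to reach deficiency $d$, so a smaller committee is the natural route to a better bound. We also leave open whether the algorithm can be made deterministic, and whether $\tO(N\sqrt n)$ is attainable on sparse graphs.

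\textbf{More broadly,} the main remaining question is exact OT with arbitrary marginals in subcubic strongly polynomial time. Our bound is polynomial in the total integer mass, so it does not settle this. A first step would be to replace $\delta^{-3}$ in Theorem~\ref{thm:general} by a power of $\log(1/\delta)$, while keeping the dependence on $n$ subcubic.

\end{document}
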